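\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{HAUPTSATZ}{Main Theorem}[section]
\newtheorem{LEMMA}[HAUPTSATZ]{Lemma}
\newtheorem{PROP}[HAUPTSATZ]{Proposition}
\newtheorem{KOR}[HAUPTSATZ]{Corollary}
\newtheorem{DEF}[HAUPTSATZ]{Definition}
\newtheoremstyle{bare}{}{}{\normalfont}{}{\bfseries}{.}{.5em}{\thmnumber{#2}}
\theoremstyle{bare}
\newtheorem{PAR}[HAUPTSATZ]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HOM}{\mathcal{HOM}}
\newcommand{\END}{\mathcal{END}}
\newcommand{\pt}{\mathrm{pt}}
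\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\title{Six-Functor-Formalisms with Finite Cohomology --- Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

We show that constructibility is forced by the six operations. The six-functor-formalisms on semialgebraic sets which satisfy localization and descent, and whose value on the point is the category of perfect complexes over a field, are in bijection with the o-minimal expansions of the real field. On complex algebraic varieties, a thick class of complexes of sheaves which is stable under the six operations and has finite-dimensional cohomology either consists of algebraically constructible complexes, or is the class of all constructible complexes of a unique o-minimal structure. No stratification, t-structure, biduality or uniform bound is assumed.

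\tableofcontents

\section{Introduction}

A six-functor-formalism on a category $\mathcal S$ of spaces consists of a category $\cD(X)$ for every space $X$ and of three adjoint pairs
\[ f^* \dashv f_*, \qquad f_! \dashv f^!, \qquad \otimes \dashv \HOM, \]
related by base change and projection formulas. How to {\em construct} such data coherently is now well understood. H\"ormann \cite{Hor} does this for derivators, by means of compactifications, and \cite{LZ, HM, CLL} do it for $\infty$-categories. On locally compact spaces the outcome is the formalism of {\em all} complexes of sheaves \cite[Example I]{Hor}.

Most applications use a much smaller formalism, in which cohomology is finite-dimensional. It is usually obtained by choosing a class of tame sets (algebraic, semialgebraic, globally subanalytic, \dots), defining constructible sheaves accordingly, and proving a finiteness theorem. Grothendieck \cite[\S 5]{Gro} asked for the axioms that tame sets should obey, and the o-minimal structures of model theory \cite{vdD} are the commonly accepted answer. Here we reverse the procedure. We assume only the six operations and the finiteness, and we determine all possibilities.

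Fix a field $k$, and let $D(X)$ be the unbounded derived category of sheaves of $k$-vector spaces on $X$.

\medskip
\noindent{\bf Definition} (cf.\ Definition~\ref{DEFFIN}). {\em A {\bf finite formalism} on $\cS$ is a family of thick subcategories $\cC(X) \subset D(X)$ which contain the constant sheaves and are stable under the six operations, such that the objects of $\cC(\pt)$ have finite-dimensional total cohomology.}
\medskip

For an o-minimal structure $\cM$, let $D_\cM(X)$ be the category of complexes with finite-dimensional stalks which are locally constant on the members of a finite $\cM$-definable partition. The first result uses nothing but the topology of the real line. A {\em coordinate map} $\R^m \to \R^n$ is a map each of whose components is a coordinate or a constant.

\medskip
\noindent{\bf Theorem A} (cf.\ Main Theorem~\ref{MAINREAL}). {\em Every finite formalism on the category of the spaces $\R^n$ and coordinate maps equals $D_\cM$ for a unique o-minimal structure $\cM$ on $(\R,<)$. On the category of locally closed semialgebraic sets, $\cM \mapsto D_\cM$ is a bijection from o-minimal expansions of the real field to finite formalisms.}
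\medskip

In complex algebraic geometry no interval or ball is available to begin with, and a second possibility appears. There is no third.

\medskip
\noindent{\bf Theorem B} (cf.\ Main Theorem~\ref{MAINCOMPLEX}). {\em A finite formalism on the category of complex algebraic varieties, with the analytic topology, either consists of algebraically constructible complexes, or equals $D_\cM$ for a unique o-minimal expansion $\cM$ of the real field.}
\medskip

In the real case, one need not even assume that the coefficients are sheaves.

\medskip
\noindent{\bf Theorem C} (cf.\ Main Theorem~\ref{MAINABSTRACT}). {\em Let $\cD$ be a six-functor-formalism on locally closed semialgebraic sets, with values in idempotent complete stable $\infty$-categories. Assume that $\cD$ satisfies localization, that morphisms glue along open coverings, and that $\cD(\pt) = \Perf(k)$. Then $\cD$ is equivalent to $D_\cM$ for a unique o-minimal expansion $\cM$ of the real field. Every such $\cM$ occurs.}
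\medskip

In particular, biduality, homotopy invariance, a t-structure and uniform bounds on Betti numbers in families all follow from these axioms. There are exactly $2^{2^{\aleph_0}}$ such formalisms, with a smallest and no largest one. In the other direction, Theorem A is a purely cohomological criterion for o-minimality (Corollary~\ref{KORCRIT}). Theorem B, unlike Theorem C, is a statement about sheaves, and it does not list the subformalisms of the algebraically constructible one.

\begin{PAR}
The stability of $D_\cM$ under the six operations is known, see Sch\"urmann \cite{Sch}, and Edmundo--Prelli \cite{EP} for sheaves on o-minimal sites. Our subject is the converse. The closest results on abstract formalisms single out {\em one} formalism. Drew--Gallauer \cite{DG} characterize stable motivic homotopy theory as the initial one, and Zhu \cite{Zhu} and Bunke--Volpe \cite{BV} characterize the formalism of all sheaves among presentable formalisms on locally compact spaces. The comparison functor and the stalk formula in Section~\ref{SECABS} are adapted from the last two articles.

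In model theory, the nearest relative of Theorem A is Wilkie's theorem of the complement \cite{Wil}. It deduces o-minimality from uniform bounds on numbers of components together with a smoothness hypothesis. The nearest relative of Theorem B is Marker's theorem \cite{Mar} that a semialgebraic expansion of the complex field is either trivial or defines $\R$; see also Hasson--Kowalski \cite{HK}. These start inside a given o-minimal structure, whereas here tameness is the conclusion.
\end{PAR}

\begin{PAR}
The proofs rest on two facts. The first is that the constant sheaf on the support of $F$ can be built from $\HOM(F,F)$ by finitely many tensor products, cones and retracts (Section~\ref{SECSUPP}). This is a nilpotence argument of the kind used for descendable algebras \cite{Mat}, and it attaches a system of sets to every finite formalism. The second is that every object of a finite formalism is generically locally constant. In real dimension at most two this is proved in Appendix~\ref{APP}. In higher dimension we compare $i^*$ and $i^!$ along a generic fiber (Section~\ref{SECPRE}), in the spirit of Deligne's generic base change \cite{Del}.

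Sections~\ref{SECCELL} and~\ref{SECCONC} deduce a cell decomposition and Theorem A. The complex case is treated in Section~\ref{SECCOMPLEX} and the abstract case in Section~\ref{SECABS}.
\end{PAR}

\section{Finite formalisms: The axioms}

\begin{PAR}
All spaces are Hausdorff, locally compact, second countable and of finite covering dimension. The six operations and their usual formulas \cite{KS} are then available on the unbounded categories $D(X)$, cf.\ \cite{Spa, Hor}. All functors are derived. For $A \subset X$ locally closed, $k_A$ is the constant sheaf on $A$ extended by zero. We write
\[ F^\vee := \HOM(F,k_X), \qquad \END(F) := \HOM(F,F), \]
and $\DD$ for the Verdier dual. The support $\supp F$ is the {\em closure} of $\{x \mid F_x \neq 0\}$.

A complex of vector spaces is {\bf finite} if its total cohomology is finite-dimensional. A complex of sheaves is {\bf locally constant} if it is locally isomorphic to the pull-back of a finite complex. We denote by $\Sing F$ the complement of the largest open set on which $F$ is locally constant.

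We use three base categories:
\begin{itemize}
\item $\cS_{\mathrm{co}}$: the spaces $\R^n$, $n \ge 0$, and the coordinate maps;
\item $\cS_{\R}$: the locally closed semialgebraic sets and the continuous semialgebraic maps;
\item $\cS_{\C}$: the complex varieties (reduced, separated, of finite type) with the analytic topology, and the algebraic morphisms.
\end{itemize}
\end{PAR}

\begin{DEF}\label{DEFFIN}
Let $\cS$ be one of these categories. A {\bf finite formalism} on $\cS$ is a family of thick\footnote{strictly full, triangulated, and closed under direct summands} subcategories $\cC(X) \subset D(X)$, $X \in \cS$, such that:
\begin{itemize}
\item[(C1)] $\cC(X)$ contains $k_X$ and is stable under $\otimes$ and $\HOM$;
\item[(C2)] the family is stable under $f^*, f_*, f_!, f^!$ for all morphisms $f$ of $\cS$;
\item[(C3)] every object of $\cC(\pt)$ is finite.
\end{itemize}
\end{DEF}

Thus all stalks of objects of $\cC(X)$ are finite, and the Hom-spaces of $\cC(X)$ are finite-dimensional.

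\begin{PAR}\label{PARCELLS}
An {\bf o-minimal structure} on $(\R,<)$ is a sequence $\cM$ of Boolean algebras $\cM_n$ of subsets of $\R^n$, called {\em definable} sets, with three properties: it is stable under images and preimages along coordinate maps; the set $\{x<y\}$ is definable; and every definable subset of $\R$ is a finite union of points and intervals. It {\em expands the real field} if the graphs of addition and multiplication are definable.

Cells make sense for any sequence of Boolean algebras $\cM_n$. A {\bf stack} over a connected set $C \subset \R^n$ is given by continuous functions $f_1 < \dots < f_d$ on $C$, $d \ge 0$, with graphs in $\cM_{n+1}$. Its {\em members} are the $d$ graphs and the $d+1$ bands into which these cut $C \times \R$. The only {\bf cell} in $\R^0$ is the point, and the cells in $\R^{n+1}$ are the members of stacks over cells in $\R^n$. A {\bf decomposition} of $\R^{n+1}$ consists of a decomposition of $\R^n$ and a stack over each of its cells.

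The following facts are purely topological. A cell is locally closed and homeomorphic to some $\R^e$. A cell contained in a cell $C$ is either open in $C$, or nowhere dense in $C$ and of smaller dimension. A non-open cell in $\R^{n+1}$ is embedded into $\R^n$ by forgetting a suitable coordinate. The cells of a decomposition can be ordered so that each is open in the union of itself and its successors. Consequently, a complex which is locally constant on every cell $C$ of a decomposition lies in the triangulated subcategory generated by the $k_C$.

In an o-minimal structure, finitely many definable sets are always unions of cells of one decomposition \cite[Ch.~3]{vdD}. For $X \subset \R^n$ definable and locally closed, $D_\cM(X)$ consists of the complexes that are locally constant on each member of a finite partition of $X$ into cells. We call them {\bf $\cM$-constructible}.
\end{PAR}

We recall the known direction of the classification, cf.\ \cite[Ch.~2]{Sch}.

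\begin{PROP}\label{PROPKNOWN}
If $\cM$ is an o-minimal expansion of the real field, then $D_\cM$ is a finite formalism on $\cS_\R$, and $F \cong \DD\DD F$ for all its objects.
\end{PROP}
\begin{proof}
Thickness and stability under $\otimes$ and $f^*$ are clear. For $f_!$, the graph of $f$ reduces us to the projection $\pi: \R^{n+1} \to \R^n$ and the sheaf $k_C$ for a cell $C$. Then $\pi_! k_C$ is $k_{\pi(C)}$ or $k_{\pi(C)}[-1]$.

For duality, embed $X$ semialgebraically into a compact cube and triangulate \cite[Ch.~8]{vdD}. For an open $e$-simplex $\sigma$, the functor $\DD$ exchanges $k_\sigma$ and $k_{\overline\sigma}[e]$, and the biduality map is invertible. Hence $\DD$ is an involution of $D_\cM(X)$. Finally $\HOM(F,G) \cong \DD(F \otimes \DD G)$, $f_* \cong \DD f_! \DD$ and $f^! \cong \DD f^* \DD$.
\end{proof}

\section{Supports}\label{SECSUPP}

In this section $\cC$ is a finite formalism on any of the three base categories. The first lemma is a form of the well-known ghost lemma.

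\begin{LEMMA}\label{LEMGHOST}
Let $X$ have dimension at most $d$, and let $\cG$ be a sheaf on $X$. A composition $G_{d+2} \to \dots \to G_1 \to G_0 \to \cG[j]$ in $D(X)$ vanishes if each of the maps $G_{i+1} \to G_i$ is zero on cohomology sheaves.
\end{LEMMA}
\begin{proof}
The sheaves $k_U$, for $U$ open, generate the category of sheaves. Since $k$ is a field, the subsheaves of $k_U$ are the $k_V$ with $V \subset U$ open. We have $\Ext^i(k_U/k_V, \cG)=0$ for $i > d+1$, because $U$ and $V$ have cohomological dimension at most $d$. By Baer's criterion, $\cG$ has injective dimension $e \le d+1$.

We show by induction on $e$ that $e+1$ maps suffice. Embed $\cG$ into an injective sheaf $\mathcal I$. Since $\Hom(G,\mathcal I[j]) = \Hom(\cH^{-j}G, \mathcal I)$, the composition $G_1 \to \mathcal I[j]$ is zero. This settles $e=0$. In general it shows that $G_1 \to \cG[j]$ factors through $(\mathcal I/\cG)[j-1]$.
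\end{proof}

\begin{PROP}\label{PROPSUPP}
If $F \in \cC(X)$ and $A = \supp F$, then $k_A \in \cC(X)$.
\end{PROP}
\begin{proof}
Form the triangle $I \xrightarrow{\varepsilon} k_X \xrightarrow{\eta} \END(F)$, where $\eta$ corresponds to $\id_F$. On $U := X \setminus A$ the map $\varepsilon$ is invertible. For $x \in A$, the class of $\id_F$ in
\[ \cH^0\END(F)_x = \varinjlim_{V \ni x} \Hom(F|_V,F|_V) \]
is nonzero, so $\varepsilon_x = 0$.

Let $N \ge \dim X + 2$. The map $\varepsilon^{\otimes N}: I^{\otimes N} \to k_X$ is a composition of $N$ maps $\id \otimes \varepsilon$, each with zero stalks on $A$. By Lemma~\ref{LEMGHOST} its restriction to $A$ vanishes, so it factors through $k_U \to k_X$. The composition
\[ k_U \cong k_U \otimes I^{\otimes N} \longrightarrow I^{\otimes N} \longrightarrow k_U \]
is invertible on $U$, hence invertible. Thus $k_U$ is a summand of $I^{\otimes N} \in \cC(X)$, and $k_A$ is the cone of $k_U \to k_X$.
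\end{proof}

\begin{PAR}\label{PARQ}
Let $F \in D(X)$ have finite stalk at $x$. Lifting a basis of $H^*(F_x)$ to a neighborhood of $x$, we obtain there a triangle
\[ V \longrightarrow F \longrightarrow Q \]
with $V$ constant and finite and $Q_x=0$. If $\END(Q)_x = 0$, then $\id_Q$ vanishes near $x$, so $F$ is locally constant near $x$.
\end{PAR}

\begin{DEF}
Let $\cB(X)$ be the Boolean algebra of subsets of $X$ generated by the supports of the objects of $\cC(X)$. Its members are called {\bf $\cB$-sets}.
\end{DEF}

\begin{PROP}\label{PROPB}
\begin{enumerate}
\item A locally closed set $A$ is a $\cB$-set if and only if $k_A \in \cC(X)$. Closures of $\cB$-sets are $\cB$-sets.
\item Preimages of $\cB$-sets under morphisms of $\cS$ are $\cB$-sets, and so are the closures of their images.
\item A $\cB$-set has finitely many connected components, and these are $\cB$-sets.
\item For $F \in \cC(X)$, the set $\Sing F$ is a $\cB$-set.
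\end{enumerate}
\end{PROP}
\begin{proof}
1. Supports are stable under finite unions, and by Proposition~\ref{PROPSUPP} under intersections, since $k_A \otimes k_B = k_{A \cap B}$. So a $\cB$-set is a finite union of sets $A \setminus B$ with $B \subset A$ supports, and $k_{A \setminus B} \in \cC(X)$. Its closure is the support of the sum of these sheaves. If $A$ is a locally closed $\cB$-set, then $\overline A$ and $\overline A \setminus A$ are therefore supports, whence $k_A \in \cC(X)$. Conversely, these two sets are the supports of $k_A$ and of the cone of $k_A \to k_{\overline A}$.

2. We have $f^*k_A = k_{f^{-1}A}$ and $\supp f_* k_{\overline A} = \overline{f(A)}$.

3. It suffices to treat locally closed $A$. The space $H^0(A,k) = \Hom(k_A,k_A)$ is finite-dimensional, so $A$ has only finitely many open and closed subsets. The minimal nonempty ones are the components $A'$, and $k_{A'}$ is a summand of $k_A$.

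4. We claim that $\Sing F$ is the support of the cone of $F^\vee \otimes F \to \END(F)$. This map is invertible where $F$ is locally constant. If it is invertible near $x$, then $F$ is dualizable near $x$, and so is the object $Q$ of \ref{PARQ}. Then $\END(Q) \cong Q^\vee \otimes Q$ has zero stalk at $x$.
\end{proof}

We will use Proposition~\ref{PROPB} without further mention. It shows, for instance, that points, diagonals, and products, interiors and boundaries of $\cB$-sets are $\cB$-sets. It does {\em not} yet give stability under images.

\section{Preliminaries for the classification}\label{SECPRE}

\begin{PAR}
Let $X$ and $Y$ be manifolds, $m = \dim Y$ and $y \in Y$. Let $T_y$ be the cone of the fundamental class $c_y: k_{\{y\}}[-m] \cong y_*y^!k_Y \to k_Y$. Write $p: X \times Y \to Y$ for the projection and $i: X \to X \times Y$ for the fiber over $y$. For $G \in D(X \times Y)$ define the {\bf defect}
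\[ \delta_y(G) := i^!(G \otimes p^*T_y) \in D(X). \]
It is an exact functor of $G$, it commutes with restriction to open subsets, and there is a triangle
\begin{equation}\label{eqdefect} i^*G[-m] \longrightarrow i^!G \longrightarrow \delta_y(G). \end{equation}
For $X = \pt$ we obtain a complex of vector spaces $\delta_y(G)$, which vanishes if $G$ is locally constant near $y$.
\end{PAR}

\begin{LEMMA}\label{LEMDEFECT}
\begin{enumerate}
\item If $p$ is proper on $\supp G$, and $p_*G$ is locally constant near $y$, then $\Gamma(X,\delta_y G)=0$.
\item If $\delta_y(G)=0$ and $\delta_x(i^*G)=0$ for some $x \in X$, then $\delta_{(x,y)}(G)=0$.
\item Let $F \in D(Y)$ have finite stalk at $y$. If $\delta_y(F \oplus F^\vee \oplus \END(F))=0$, then $F$ is locally constant near $y$.
\end{enumerate}
\end{LEMMA}
\begin{proof}
1. Base change and the projection formula give
\[ \Gamma(X,\delta_yG) \cong y^!p_*(G \otimes p^*T_y) \cong \delta_y(p_*G). \]

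2. The class $c_{(x,y)}$ is the composition of $i_*c_x[-m]$ and $p^*c_y$. Hence there is a triangle $i_*T_x[-m] \to T_{(x,y)} \to p^*T_y$. Applying $x^!i^!(G \otimes -)$ gives a triangle $\delta_x(i^*G)[-m] \to \delta_{(x,y)}(G) \to x^!\delta_y(G)$.

3. Take $Q$ as in \ref{PARQ}. Near $y$, the object $\END(Q)$ lies in the triangulated subcategory generated by $k$, $F$, $F^\vee$ and $\END(F)$. So its defect vanishes, and
\[ \END(Q)_y[-m] \cong y^!\HOM(Q,Q) \cong \HOM(Q_y, y^!Q) = 0. \qedhere \]
\end{proof}

\begin{LEMMA}\label{LEMCOVER}
Let $\pi: Z \to Y$ be a continuous map with finite fibers.
\begin{enumerate}
\item If $\pi_!k_Z$ is locally constant, then $\pi$ is a finite covering.
\item If $Y = \C$, $Z$ has no isolated points and $\Sing(\pi_!k_Z)$ is finite, then $\pi$ is open.
\end{enumerate}
\end{LEMMA}
\begin{proof}
Let $\pi^{-1}(y) = \{z_1,\dots,z_d\}$, and choose disjoint compact neighborhoods $N_j$ of the $z_j$, as small as we wish. If $U$ is a small neighborhood of $y$, then $\pi^{-1}U$ misses their boundaries. Thus $\pi^{-1}U$ is the topological sum of the sets $Z_j := N_j \cap \pi^{-1}U$, which are proper over $U$, and of a remainder $Z_0$. Each $\pi_!k_{Z_j}$ is a summand of $\pi_!k_Z|_U$, and its rank counts the points in the fibers of $Z_j$.

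In case 1 these ranks are constant near $y$, namely $0$ for $j=0$ and $1$ otherwise. A proper bijection is a homeomorphism. In case 2, take for $U$ a small disc. For $j \ge 1$ the rank is constant on $U \setminus \{y\}$, and nonzero because $Z_j \ne \{z_j\}$. So $\pi(N_j) \supset U$.
\end{proof}

\section{The construction of the o-minimal structure}\label{SECCELL}

Let $\cC$ be a finite formalism on $\cS_{\mathrm{co}}$. The set $\{x<y\}$ is a component of the complement of the diagonal, so it is a $\cB$-set. Hence all boxes are $\cB$-sets. The $\cB$-sets in $\R$ are the finite unions of points and intervals.

\begin{PROP}\label{PROPGENERIC}
For every $F \in \cC(\R^n)$, the set $\Sing F$ is nowhere dense.
\end{PROP}
\begin{proof}
For $n=1$ this is Proposition~\ref{PROPPLANE}, and then $\Sing F$ is finite. By Lemma~\ref{LEMDEFECT}, 3.\ it suffices to prove that, for every $G \in \cC(\R^n)$, the points $z$ with $\delta_z(G)=0$ are dense. We know this for $n=1$ and argue by induction.

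Write $\R^n = X \times \R$. For a compact box $B \subset X$ with rational corners, put $G_B := G \otimes k_{B \times \R}$. Let $t \in \R$ lie outside the countable set $\bigcup_B \Sing(p_*G_B)$. Then $\Gamma(X,\delta_tG_B)=0$ for all $B$, by Lemma~\ref{LEMDEFECT}, 1.

The complex $\delta_tG_B$ is supported on $B$, and $\delta_tG \to \delta_tG_B$ is invertible on the interior $B^\circ$. So for $U \supset B$ open, the restriction $\Gamma(U,\delta_tG) \to \Gamma(B^\circ,\delta_tG)$ factors through $\Gamma(U,\delta_tG_B) = 0$. Therefore all stalks of $\delta_tG$ vanish. Now apply the induction hypothesis to $G|_{X \times \{t\}}$ and use Lemma~\ref{LEMDEFECT}, 2.
\end{proof}

Cells and decompositions now refer to the Boolean algebras $\cB(\R^n)$. The shape of the following induction is that of the cell decomposition theorems in \cite{KPS, Wil}.

\begin{PROP}\label{PROPCELL}
For all $n$ the following hold.
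\begin{itemize}
\item[$(\mathrm I_n)$] Every $F \in \cC(\R^n)$ is locally constant on each cell of some decomposition.
\item[$(\mathrm J_n)$] Finitely many $\cB$-sets in $\R^n$ are always unions of cells of one decomposition.
\end{itemize}
\end{PROP}
\begin{proof}
All cells are $\cB$-sets, because the bands of a stack are the components of the complement of its graphs. Statement $(\mathrm I_n)$ implies $(\mathrm J_n)$: apply it to a sum of sheaves $k_A$ with $A$ closed. The case $n=0$ is trivial. Assume $(\mathrm I_n)$, and denote all projections to $\R^n$ by $\pi$.

\medskip
STEP 1: {\em Let $C \subset \R^n$ be a cell and $W \subset C \times \R^m$ a locally closed $\cB$-set. If $C \setminus \pi(W)$ is dense in $C$, then $\pi(W)$ is nowhere dense in $C$.}

Let $q: W \to C$ be the projection. The complex $q_*k$ is the restriction to $C$ of $\pi_*\END(k_W) \in \cC(\R^n)$. By $(\mathrm I_n)$ it is locally constant on a dense open subset of the manifold $C$. For $x \notin \pi(W)$ we have $x^!q_*k=0$ by base change. Hence $q_*k$ vanishes on that open subset. But its support is the closure of $\pi(W)$ in $C$.

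\medskip
STEP 2: {\em $(\mathrm J_{n+1})$ holds.}

We may assume that the given sets $A_1, \dots, A_r$ are closed. Call a cell $C \subset \R^n$ {\em good} if there is a stack over $C$ such that each $A_i \cap (C \times \R)$ is a union of its members. A cell contained in a good cell is good. By $(\mathrm J_n)$ it therefore suffices to show that every cell $C$ is a finite union of good cells. We use induction on $\dim C$. This allows us, whenever we subdivide $C$, to consider only the cells which are open in $C$.

Let $Z$ be the union of the boundaries of the sets $A_i \cap (C \times \R)$ in $C \times \R$. It is a $\cB$-set, closed and nowhere dense in $C \times \R$. For each rational open interval $I$, the set $\{x \mid I \subset Z_x\}$ is closed and nowhere dense in $C$. By Baire's theorem, the fiber $Z_x$ has empty interior for a dense set of $x$. These fibers are finite, being $\cB$-sets.

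By $(\mathrm I_n)$ we may assume that $\pi_!k_Z$ is locally constant on $C$. It is then a sheaf of some rank $d$, and every finite fiber has exactly $d$ points. Apply Step 1 to
\[ W := \{(x,y_0,\dots,y_d) \mid y_0 < \dots < y_d, \ y_j \in Z_x \text{ for all } j\}. \]
The closure of $\pi(W)$ in $C$ is a nowhere dense $\cB$-set. After a further subdivision, $W$ is empty, so all fibers are finite. By Lemma~\ref{LEMCOVER}, $Z \to C$ is a covering. Hence $Z$ is the union of the graphs of continuous functions $f_1 < \dots < f_d$. These graphs are the components of $Z$, so they are $\cB$-sets.

Each band of this stack is connected and misses $Z$, so it is contained in $A_i$ or disjoint from it. The set $\{x \in C \mid (x,f_j(x)) \in A_i\}$ is the image of a $\cB$-set and is closed in $C$, so it is a $\cB$-set. Subdividing $C$ along these sets gives good cells.

\medskip
STEP 3: {\em $(\mathrm I_{n+1})$ holds.}

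Let $F \in \cC(\R^{n+1})$, and choose a decomposition in which $\Sing F$ is a union of cells. By Proposition~\ref{PROPGENERIC}, $F$ is locally constant on the open cells. Any other cell $C$ is embedded by a coordinate projection $\rho: \R^{n+1} \to \R^n$, so
\[ F|_C \cong (\rho^*\rho_!(F \otimes k_C))|_C. \]
By $(\mathrm I_n)$, $C$ is a finite union of $\cB$-sets on which $F$ is locally constant. Refine all of these using $(\mathrm J_{n+1})$.
\end{proof}

\section{Conclusion (real case)}\label{SECCONC}

\begin{HAUPTSATZ}\label{MAINREAL}
\begin{enumerate}
\item For every finite formalism $\cC$ on $\cS_{\mathrm{co}}$ there is a unique o-minimal structure $\cM$ on $(\R,<)$ with $\cC = D_\cM$, namely $\cM_n = \cB(\R^n)$.
\item The map $\cM \mapsto D_\cM$ is an isomorphism from the ordered set of o-minimal expansions of the real field to the ordered set of finite formalisms on $\cS_\R$.
\end{enumerate}
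\end{HAUPTSATZ}
\begin{proof}
1. By Proposition~\ref{PROPCELL}, every $\cB$-set is a finite union of cells. So $\cB$ is stable under forgetting the last coordinate. Using permutations and graphs, it is stable under all images along coordinate maps. Hence $\cM := \cB$ is an o-minimal structure. We have $\cC \subset D_\cM$ by $(\mathrm I_n)$. The reverse inclusion follows from \ref{PARCELLS}, since $k_C \in \cC(\R^n)$ for all cells $C$.

For any o-minimal $\cM$, the supports of the objects of $D_\cM(\R^n)$ are the closed definable sets, and these generate $\cM_n$. This gives uniqueness, and shows that $D_\cM \subset D_{\cM'}$ if and only if $\cM \subset \cM'$.

2. The map is defined by Proposition~\ref{PROPKNOWN}. Given $\cC$, apply 1.\ to its restriction to $\cS_{\mathrm{co}}$. The graphs of addition and multiplication are $\cB$-sets, so $\cM$ expands the real field. For an inclusion $e: X \to \R^n$ we have $F \cong e^*e_!F$. Hence $F \in \cC(X)$ if and only if $e_!F \in \cC(\R^n)$, and likewise for $D_\cM$.
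\end{proof}

\begin{KOR}\label{KORCRIT}
Let $F_i \in D(\R^{n_i})$ be any family of complexes. The following are equivalent.
\begin{enumerate}
\item All $F_i$ are constructible for one o-minimal expansion of the real field.
\item Every complex on the point obtained from $k$ and the $F_i$ by finitely many of the six operations, along polynomial maps, is finite.
\end{enumerate}
\end{KOR}
\begin{proof}
1.\ implies 2.\ by Proposition~\ref{PROPKNOWN}. Assume 2. The six operations are exact in each variable, so the thick closure of the class of all complexes so obtained is again stable under them. It is thus a finite formalism on $\cS_{\mathrm{co}}$ for which graphs of polynomials are $\cB$-sets.
\end{proof}

For $F_i = k_{A_i}$, this decides whether locally closed sets $A_i$ generate an o-minimal structure.

\begin{KOR}
The ordered set of finite formalisms on $\cS_\R$ does not depend on $k$. It has cardinality $2^{2^{\aleph_0}}$. Its least element is the semialgebraically constructible formalism, and there are two elements without a common upper bound.
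\end{KOR}
\begin{proof}
For every subfield $K \subset \R$, the power functions $x^r$, $r \in K$, generate an o-minimal structure with field of exponents $K$ \cite{Mil}. There are $2^{2^{\aleph_0}}$ subfields. The upper bound holds because definable sets are Borel. By \cite{RSW}, there are two o-minimal expansions of the real field with no common o-minimal expansion.
\end{proof}

\section{The classification on complex varieties}\label{SECCOMPLEX}

\begin{PAR}\label{PARCOMPLEX}
For a complex variety $X$, let $D^b_c(X)$ be the category of algebraically constructible complexes. If $\cM$ is an o-minimal expansion of the real field, let $D_\cM(X)$ consist of the complexes which are $\cM$-constructible on every affine open subset, embedded in some $\C^n = \R^{2n}$. This is a finite formalism on $\cS_\C$, by Proposition~\ref{PROPKNOWN} and the Mayer--Vietoris triangles of finite affine coverings.

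Every variety has a finite stratification by affine varieties. Hence a finite formalism on $\cS_\C$ is determined by its values on the spaces $\C^n$.

Fix a finite formalism $\cC$ on $\cS_\C$. We distinguish two cases, according to whether the following holds:
\begin{itemize}
\item[(\dag)] Every closed $\cB$-set in $\C$ is finite or equal to $\C$.
\end{itemize}
Under (\dag), all $\cB$-sets in $\C$ are finite or cofinite. Moreover $\cC(\C) \subset D^b_c(\C)$, because $\Sing F$ is nowhere dense by Proposition~\ref{PROPPLANE}.
\end{PAR}

\begin{LEMMA}\label{LEMHOL}
Assume {\rm (\dag)}. Let $V \subset \C$ be cofinite and let $f: V \to \C$ be continuous with graph in $\cB(V \times \C)$. Then $f$ is holomorphic.
\end{LEMMA}
\begin{proof}
Let $g = a + bf$ with $a,b \in \C[z]$. The graph of $g$ is closed in $V \times \C$ and is an image of the graph of $f$, so it is a $\cB$-set. Thus the fibers of $g$ are finite or cofinite, and $g_!k_V \in \cC(\C)$. If $g$ is not constant, its fibers are finite, and it is open by Lemma~\ref{LEMCOVER}, 2. In either case, on every closed disc in $V$, the maximum of $|g|$ is attained on the boundary.

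Now use Rudin's converse of the maximum principle \cite[Theorem 12.13]{Rud}: if a vector space of continuous functions on a closed disc contains $1$, is stable under multiplication by $z$, and all its members attain their maximum modulus on the boundary, then all its members are holomorphic in the interior.
\end{proof}

The boxes in the proof of Proposition~\ref{PROPGENERIC} are not available here. The next lemma replaces them.

\begin{LEMMA}\label{LEMGENUS}
Let $\Sigma$ be a smooth connected projective curve of genus $2$, and $G \in D^b_c(\Sigma)$. If $\Gamma(\Sigma,G)=0$, then $G=0$.
\end{LEMMA}
\begin{proof}
A simple perverse sheaf is a skyscraper or of the form $(R^0j_*L)[1]$, with $L$ a local system of rank $r>0$ on a dense open subset. In the second case all stalks of $R^0j_*L$ have dimension at most $r$, so the Euler characteristic is at least $-r\chi(\Sigma) = 2r$. Hence every perverse sheaf $P \neq 0$ has $\chi(\Sigma,P)>0$. As its cohomology lies in degrees $-1,0,1$, we get $H^0(\Sigma,P) \neq 0$.

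The spectral sequence $E_2^{a,b} = H^a(\Sigma,{}^p\cH^bG) \Rightarrow H^{a+b}(\Sigma,G)$ has the three columns $a=-1,0,1$. No differential meets the middle one. So all ${}^p\cH^bG$ vanish.
\end{proof}

\begin{PROP}\label{PROPALG}
If {\rm (\dag)} holds, then $\cC(X) \subset D^b_c(X)$ for all $X$.
\end{PROP}
\begin{proof}
We use induction on $n = \dim X$. It suffices to show that each $F \in \cC(X)$ is locally constant on a Zariski dense open subset, so we may assume $X$ affine and irreducible. Choose a finite surjection $f: X \to \C^n$. Over the locus where $f$ is \'etale, $F$ is locally a summand of $f^*f_*F$. This reduces us to $X = \C^n$. By \ref{PARCOMPLEX} we may assume $n \ge 2$. The following two steps show that $\Sing F$ lies in a hypersurface.

\medskip
STEP 1: {\em $\Sing F \neq \C^n$.}

Choose an \'etale map from a dense open subset $\Sigma^\circ \subset \Sigma$ to $\C$. Pull $F$ back to $\Sigma^\circ \times \C^{n-1}$ and extend by zero, obtaining $F' \in \cC(\Sigma \times \C^{n-1})$. Put $G := F' \oplus (F')^\vee \oplus \END(F')$.

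By induction there is $y \in \C^{n-1}$ near which $p_*G$ is locally constant. By (\ref{eqdefect}), $\delta_yG$ lies in $\cC(\Sigma)$, hence in $D^b_c(\Sigma)$. Lemma~\ref{LEMDEFECT}, 1.\ and Lemma~\ref{LEMGENUS} give $\delta_yG=0$. Choose $x \in \Sigma^\circ$ near which $G|_{\Sigma \times \{y\}}$ is locally constant. By Lemma~\ref{LEMDEFECT}, 2.\ and 3., $F'$ is locally constant near $(x,y)$. So $F$ is locally constant near the image of this point.

\medskip
STEP 2: {\em A closed $\cB$-set $A \subsetneq \C^n$ is not Zariski dense.}

We may assume $0 \notin A$. Consider the involution
\[ \tau(z) := (z_1/z_n, \dots, z_{n-1}/z_n, 1/z_n) \]
of $\{z_n \ne 0\}$. Let $A'$ be the closure in $\C^n$ of $\tau(A \cap \{z_n \ne 0\})$. It is a $\cB$-set, and it suffices to show that it is not Zariski dense. Since $A$ stays away from $0$, there is a constant $c$ with
\begin{equation}\label{eqgrowth} |w| \le c(1+|u|) \quad \text{for all } (u,w) \in A' \subset \C^{n-1} \times \C. \end{equation}
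The fibers of $\pi: A' \to \C^{n-1}$ are bounded $\cB$-sets, hence finite. By induction and Lemma~\ref{LEMCOVER}, $\pi$ is a covering of some degree $d \geq 0$ over a nonempty Zariski open set $U$.

For $u \in U$ let $\sigma_j(u)$ be the $j$-th elementary symmetric function of the points of $A'_u$. This function is continuous. Its graph is closed in $U \times \C$, and is an image of the $\cB$-set of tuples $(u,w_1,\dots,w_d)$ with distinct $w_i \in A'_u$. So the graph is a $\cB$-set. By Lemma~\ref{LEMHOL}, $\sigma_j$ is holomorphic in each variable, hence holomorphic. By (\ref{eqgrowth}) and the theorems of Riemann and Liouville, it extends to a polynomial. Over $U$, the set $A'$ is therefore the zero set of the nonzero polynomial $w^d - \sigma_1w^{d-1} + \dots \pm \sigma_d$.
\end{proof}

When (\dag) fails, we have to produce the real line. We use a result of Banakh--Jab\l o\'nska--Jab\l o\'nski \cite{BJJ} and include a proof. A {\em continuum} is a nonempty compact connected set.

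\begin{LEMMA}\label{LEMSUM}
Let $K,L \subset \C$ be continua. If there are $\R$-linearly independent $a \in K-K$ and $b \in L-L$, then $K+L$ has nonempty interior.
\end{LEMMA}
\begin{proof}
Let $\Lambda := \Z a + \Z b$. In the $\epsilon$-neighborhoods of $K$ and $L$, choose paths $\alpha,\beta$ with $\alpha(1)-\alpha(0)=a$ and $\beta(1)-\beta(0)=b$. Then $(s,t) \mapsto \alpha(s)+\beta(t)$ induces a map $(\R/\Z)^2 \to \C/\Lambda$ of degree $\pm1$, which is surjective. Letting $\epsilon \to 0$ shows that the compact set $K+L$ surjects onto $\C/\Lambda$. Apply Baire's theorem.
\end{proof}

The group $H$ in the next proof is the limit group of a curve, introduced for o-minimal groups by Peterzil--Steinhorn \cite{PS}.

\begin{PROP}\label{PROPLINE}
If {\rm (\dag)} fails, then $\R \in \cB(\C)$.
\end{PROP}
\begin{proof}
STEP 1: {\em There is a proper injective path $\gamma: [0,\infty) \to \C$ whose image $\Gamma$ is a $\cB$-set.}

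Let $A \subsetneq \C$ be an infinite closed $\cB$-set. Translate it away from $0$, apply $z \mapsto 1/z$ and take the closure. Thus we may assume $A$ compact. As it has finitely many components, it contains a continuum with more than one point. By Lemma~\ref{LEMSUM}, the compact $\cB$-set $A+iA$ has nonempty interior. Let $\Omega$ be a component of this interior, and put $M := \overline\Omega$.

The images of $M$ under the maps $z \mapsto \lambda z + \mu$ provide every point of $\C$ with a basis of compact neighborhoods $N$ which are $\cB$-sets. Each $M \cap N$ has finitely many components, so $M$ is locally connected. For every point $x$, the connected set $\Omega \setminus \{x\}$ is dense in $M \setminus \{x\}$, so $M$ has no cut points.

By a classical theorem \cite[Ch.~VI, \S 2]{Why}, every complementary component of a nondegenerate locally connected plane continuum without cut points is bounded by a simple closed curve. We obtain a simple closed curve $J$ which is a $\cB$-set. Translate so that $0 \in J$. The image of $J \setminus \{0\}$ under $z \mapsto 1/z$ is a closed $\cB$-set homeomorphic to $\R$. Remove a point, and let $\Gamma$ be the closure of one of the two components.

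\medskip
STEP 2: {\em We may assume that $\Gamma$ contains no straight segment.}

An open segment in $\Gamma$ is a component of $\Gamma$ minus two points, so it is a $\cB$-set. After an affine transformation it is $(0,1)$. The image of $(0,1)^3$ under $(a,b,c) \mapsto (a-b)/c$ is $\R$.

\medskip
STEP 3: {\em The limit group.}

Let $H$ be the set of limits of sequences $\gamma(s_m)-\gamma(t_m)$ with $s_m,t_m \to \infty$. It is the fiber over $0$ of the closure of
\[ \{(a-b,1/b) \mid a,b \in \Gamma,\ b \neq 0\} \subset \C^2, \]
so it is a closed $\cB$-set. Clearly $H=-H$. It meets the unit circle, since for each $t$ there is $s>t$ with $|\gamma(s)-\gamma(t)|=1$.

An unbounded $\cB$-subset of $\Gamma$ has finitely many components, so it contains a tail $\gamma([T,\infty))$. Let $h \in H$, and apply this to $\Gamma \cap (\Gamma - N)$, where $N$ runs through the compact $\cB$-neighborhoods of $h$. It follows that the distance from $\gamma(t)+h$ to $\Gamma$ tends to $0$ as $t \to \infty$. Using this for $h$ and then for $h' \in H$ gives $h+h' \in H$. Thus $H$ is a nonzero closed subgroup of $\C$ with finitely many components. It is a real line, in which case we are done, or it is $\C$.

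\medskip
STEP 4: {\em $H \neq \C$.}

Suppose $H=\C$. Then each set $E_m := \{\gamma(s)-\gamma(t) \mid s,t>m\}$ is dense. Given a nonempty open $O \subset \C$, we can therefore find subarcs $\alpha,\beta$ of $\gamma((m,\infty))$ with $\alpha-\beta \subset O$. Since $\alpha$ is not straight, $\alpha - \beta$ has interior by Lemma~\ref{LEMSUM}. So $E_m$ has dense interior, and $E := \bigcap_m E_m$ is comeager.

For $h \in E$ the $\cB$-set $\Gamma \cap (\Gamma - h)$ is unbounded, so it contains $\gamma(m)$ for some integer $m$. Thus $E \subset \bigcup_m (\Gamma - \gamma(m))$. The right hand side is meager, because $\Gamma$ is closed and has no interior. This is a contradiction.
\end{proof}

\begin{HAUPTSATZ}\label{MAINCOMPLEX}
For a finite formalism $\cC$ on $\cS_\C$, exactly one of the following holds.
\begin{enumerate}
\item $\cC(X) \subset D^b_c(X)$ for all $X$.
\item $\cC = D_\cM$ for a unique o-minimal expansion $\cM$ of the real field.
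\end{enumerate}
In particular, no finite formalism lies strictly between the algebraically constructible and the semialgebraically constructible complexes.
\end{HAUPTSATZ}
\begin{proof}
The sheaf $k_\R$ on $\C$ shows that the alternatives exclude each other. By Propositions~\ref{PROPALG} and~\ref{PROPLINE} it remains to derive 2.\ from $\R \in \cB(\C)$.

Write $\iota: \R^n \to \C^n$ for the inclusions, and put $\cC'(\R^n) := \{F \mid \iota_*F \in \cC(\C^n)\}$. These thick subcategories contain the constant sheaves. The functor $\iota_*$ commutes with $\otimes$ and $\HOM$. For a real polynomial map $f: \R^m \to \R^n$ with complexification $g$ we have
\begin{gather*}
\iota_*f_* \cong g_*\iota_*, \qquad \iota_*f^*F \cong k_{\R^m} \otimes g^*\iota_*F, \\
\iota_*f_! \cong g_!\iota_*, \qquad \iota_*f^!F \cong \HOM(k_{\R^m}, g^!\iota_*F).
\end{gather*}
By Main Theorem~\ref{MAINREAL}, $\cC' = D_\cM$ for a unique o-minimal $\cM$, and $\cM$ contains the graphs of polynomials.

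Let $\lambda: \C^{2n} \to \C^n$ be $(x,y) \mapsto x+iy$. Then $h := \lambda\iota$ is the usual identification $\R^{2n} \cong \C^n$. For $F \in D(\C^n)$ we have $\iota_*h^*F \cong k_{\R^{2n}} \otimes \lambda^*F$ and $F \cong \lambda_*\iota_*h^*F$. Hence $F \in \cC(\C^n)$ if and only if $h^*F \in \cC'(\R^{2n})$. So $\cC$ and $D_\cM$ agree on all $\C^n$, and by \ref{PARCOMPLEX} everywhere.
\end{proof}

\section{The classification of abstract six-functor-formalisms}\label{SECABS}

\begin{PAR}\label{PARAXIOMS}
In this section $D(X)$ and $D_\cM(X)$ denote the natural $\infty$-categorical enhancements, and $\Perf(k) \subset D(k)$ is the category of finite complexes. Let $\cD$ be a functor from $\cS_\R^{\mathrm{op}}$ to small, idempotent complete, stable symmetric monoidal $\infty$-categories and exact symmetric monoidal functors. Consider the following axioms.
\begin{itemize}
\item[(A1)] {\em Six operations.} Each $\cD(X)$ is closed monoidal, and each $f^*$ has a right adjoint $f_*$. For an open embedding $\iota$, the functor $\iota^*$ has a left adjoint $\iota_!$ which satisfies base change and the projection formula. For $f$ proper, $f_*$ satisfies base change and the projection formula, and has a right adjoint $f^!$.
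\item[(A2)] {\em Localization.} $\cD(\emptyset)=0$, and for a closed embedding $i$ with open complement $\iota$, the pair $(i^*,\iota^*)$ is conservative.
\item[(A3)] {\em Descent.} For $F,G \in \cD(X)$, the presheaf $U \mapsto \mathrm{Map}(F|_U,G|_U)$ on the open semialgebraic subsets of $X$ satisfies descent for all coverings by such subsets, finite or not.
\item[(A4)] {\em Finiteness.} $\cD(\pt) \simeq \Perf(k)$ as symmetric monoidal $\infty$-categories.
\end{itemize}
By base change, $\iota_!$ and $i_*$ are fully faithful, and (A2) gives cofiber sequences $\iota_!\iota^* \to \id \to i_*i^*$. Every morphism of $\cS_\R$ factors as $\overline f \circ \iota$ with $\overline f$ proper and $\iota$ an open embedding, and $f_! := \overline f_*\iota_!$ as in \cite{Hor}. We do not need the coherence of these functors, for which see \cite{LZ, CLL}.
\end{PAR}

\begin{PAR}\label{PARS}
Assume (A1--A4). For $U \subset X$ open and $K \subset X$ closed, both semialgebraic, put $1_U := \iota_!1$ and $1_K := i_*1$. Write $\Gamma(U,F)$ and $\Gamma(K,F)$ for the direct images of $F|_U$ and $F|_K$ in $\Perf(k)$. The open semialgebraic sets form a basis stable under finite intersections. So by (A3), $U \mapsto \Gamma(U,F)$ extends to a $D(k)$-valued sheaf $S(F)$ on $X$. As $X$ has finite dimension, such sheaves are hypercomplete \cite[\S 7.2]{HTT}, and $S(F) \in D(X)$.

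The coherence of $S$ is obtained as follows. The maps $1_U \to 1$ are idempotent coalgebras, with $1_U \otimes 1_V \simeq 1_{U \cap V}$ and $f^*1_U \simeq 1_{f^{-1}U}$. Idempotent coalgebras form a poset, so $U \mapsto 1_U$ is a symmetric monoidal functor, naturally in $X$. Let $P(X)$ be the category of $D(k)$-valued presheaves on our basis. We get symmetric monoidal $k$-linear left adjoints
\[ \mathrm{Ind}\,\cD(X) \xleftarrow{\ \Phi\ } P(X) \xrightarrow{\ a\ } D(X), \]
natural in $X$, which send $U$ to $1_U$ and to $k_U$, respectively. On $\cD(X)$, the functor $S$ is the composition of the right adjoint of $\Phi$ with $a$. By \cite[\S 7.3.2]{HA} it is therefore lax monoidal and comes with coherent exchange maps $f^*S \to Sf^*$. If these structure maps are invertible, $S$ is a natural transformation of functors to symmetric monoidal $\infty$-categories.
\end{PAR}

\begin{LEMMA}\label{LEMSTALK}
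\begin{enumerate}
\item Let $K_1 \supset K_2 \supset \cdots$ be closed semialgebraic subsets of $X$ whose intersection $K$ is semialgebraic. Then $1_K = \varinjlim 1_{K_m}$ in $\cD(X)$.
\item The canonical map $S(F)_x \to x^*F$ is invertible for all $x \in X$.
\item $S$ is symmetric monoidal, commutes with $f^*$, $f_*$ and $\iota_!$, and preserves all colimits that exist in $\cD(X)$.
\end{enumerate}
\end{LEMMA}
\begin{proof}
1. Axiom (A3) gives $1_{X \setminus K} = \varinjlim 1_{X \setminus K_m}$. Pass to cofibers.

2. The inclusion $\Perf(k) \subset D(k)$ preserves all colimits that exist, because linear duality is conservative on $D(k)$. Let $K_m$ be compact semialgebraic neighborhoods shrinking to $x$. The functor $\Gamma(K_1, F \otimes -): \cD(K_1) \to \Perf(k)$ is a left adjoint by (A1). So 1.\ gives $\varinjlim \Gamma(K_m,F) \simeq x^*F$ in $D(k)$. The left hand side is $S(F)_x$.

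3. Compatibility with $f_*$ follows from $\Gamma(U,f_*F) \simeq \Gamma(f^{-1}U,F)$. Everything else is checked on stalks, using 2. For colimits, note that $x^*$ is a left adjoint.
\end{proof}

\begin{LEMMA}\label{LEMFF}
The functor $S: \cD(X) \to D(X)$ is fully faithful.
\end{LEMMA}
\begin{proof}
Using $\iota_!$, we may assume that $X \subset \R^n$ is compact. Let $\mathcal N$ be the class of those $F$ for which $\mathrm{Map}(F,G) \to \mathrm{Map}(SF,SG)$ is an equivalence for all $G$. It is thick, and by Lemma~\ref{LEMSTALK} it is closed under the colimits that exist. It contains the $1_U$, by definition of $S$. Hence it contains $1_C$ for all closed semialgebraic $C$.

Let $K_m \subset X \times X$ be the union of the sets $C \times C$, where $C$ runs through the intersections of $X$ with the closed dyadic cubes of side $2^{-m}$. These sets decrease, and their intersection is the diagonal $\Delta$. For $F \in \cD(X)$ consider the functor
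\[ \Theta: \cD(X \times X) \to \cD(X), \qquad T \mapsto \pr_{2,*}(\pr_1^*F \otimes T). \]
It is a left adjoint by (A1), so $F \simeq \Theta(1_\Delta) \simeq \varinjlim \Theta(1_{K_m})$.

Axiom (A2) gives Mayer--Vietoris sequences for finite closed coverings. Hence $1_{K_m}$ lies in the thick subcategory generated by objects $1_{C \times C}$ with $C$ closed and semialgebraic. By base change and the projection formula, $\Theta(1_{C \times C}) \simeq \Gamma(C,F) \otimes 1_C$, which lies in $\mathcal N$ by (A4). Thus $F \in \mathcal N$.
\end{proof}

\begin{HAUPTSATZ}\label{MAINABSTRACT}
The map $\cM \mapsto D_\cM$ is a bijection from the o-minimal expansions of the real field to the equivalence classes of functors $\cD$ satisfying (A1--A4). The equivalence $\cD \simeq D_\cM$ is given by $S$ and commutes with the six operations.
\end{HAUPTSATZ}
\begin{proof}
Each $D_\cM$ satisfies the axioms, by Proposition~\ref{PROPKNOWN} and because it is a full subcategory of sheaves. Let $\cD$ be given. By Lemmas~\ref{LEMSTALK} and~\ref{LEMFF}, $S$ identifies $\cD$ with a family of full subcategories of the $D(X)$, which are thick by idempotent completeness.

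The functor $S$ commutes with $\HOM$, because on both sides the sections of $\HOM(F,G)$ over $U$ are the maps $F|_U \to G|_U$. It commutes with $f^!$ for $f$ proper, because on both sides the sections of $f^!G$ over $U$ are the maps $f_*1_U \to G$. Together with Lemma~\ref{LEMSTALK}, 3.\ this covers all six operations. So the image of $S$ is a finite formalism on $\cS_\R$, and it equals some $D_\cM$ by Main Theorem~\ref{MAINREAL}.

Finally, an equivalence $D_\cM \simeq D_{\cM'}$ commutes with pull-back to points. It therefore preserves supports, and $\cM = \cM'$.
\end{proof}

\appendix

\section{Sheaves on the line and the plane}\label{APP}

The following proposition uses only the finiteness of stalks. This matters in the complex case, where the cohomology of discs is not known to be finite beforehand.

\begin{PROP}\label{PROPPLANE}
Let $n \in \{1,2\}$, and let $\cT \subset D(\R^n)$ be a thick subcategory which contains the constant sheaf and is stable under $\otimes$ and $\HOM$. If all objects of $\cT$ have finite stalks, then $\Sing F$ is nowhere dense for every $F \in \cT$.
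\end{PROP}

\begin{PAR}
All open sets below are nonempty. For $W \subset \R^n$ open, let $\cT(W)$ be the thick subcategory generated by the restrictions of the objects of $\cT$. It has the same properties as $\cT$. It is stable under $\DD = (-)^\vee[n]$, and
\[ H^{-i}(U,\DD G) = H^i_c(U,G)^\vee. \]
The functor $\DD$ is conservative, since $G_x$ is the cone of $\Gamma_c(U \setminus \{x\},G) \to \Gamma_c(U,G)$. Call a sheaf or a complex {\bf thin} if its stalks vanish on a dense set.
\end{PAR}

\begin{LEMMA}\label{LEMRANK}
Let $G \in \cT(U)$, $x \in U$ and $i \in \Z$. For every sufficiently small open neighborhood $U'$ of $x$, the map $H^i_c(U',G) \to H^i_c(U,G)$ has finite rank.
\end{LEMMA}
\begin{proof}
Let $U_j$ be a decreasing basis of neighborhoods of $x$, and let $I_j \subset H^i_c(U,G)$ be the corresponding images. If all are infinite-dimensional, choose linearly independent $v_j \in I_j$. Then $\lambda \mapsto (\lambda(v_j))_j$ is a surjection $H^{-i}(U,\DD G) \to k^\N/k^{(\N)}$. It kills the classes with zero germ at $x$. This contradicts the finiteness of $(\DD G)_x$.
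\end{proof}

\begin{LEMMA}\label{LEMTHIN}
Let $G \in \cT(W)$ be thin and $i \in \Z$. There are exact sequences, natural in the open set $U \subset W$,
\[ 0 \to H^1_c(U,\cH^{i-1}G) \to H^i_c(U,G) \to H^0_c(U,\cH^iG) \to 0. \]
The first term vanishes if $n=1$. Moreover $H^0_c(U,\cH^iG)=0$ for some open $U \subset W$.
\end{LEMMA}
\begin{proof}
For a thin sheaf $\cG$ we have $H^n_c(U,\cG)^\vee = \Hom(\cG|_U,k_U) = 0$, since a nonzero subsheaf of $k_U$ is not thin. The hypercohomology spectral sequence gives the first two assertions.

Extension by zero is injective on $H^0_c(-,\cH^iG)$. So Lemma~\ref{LEMRANK} and the exact sequence show that $H^0_c(U',\cH^iG)$ is finite-dimensional for some $U'$. Among infinitely many disjoint open subsets of $U'$, one has the required property.
\end{proof}

\begin{LEMMA}\label{LEMDISCS}
A thin object $Q \in \cT(W)$ vanishes on some open subset of $W$.
\end{LEMMA}
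\begin{proof}
Suppose not. The object $P := \DD Q \otimes Q$ is thin, and $\DD P \cong \END(\DD Q)$. Put $H(U) := H^0_c(U,P)$. The identity of $\DD Q$ is a linear form on $H(W)$ whose restriction to every $H(U)$ is nonzero. Hence all the maps $H(U') \to H(U)$, for $U' \subset U \subset W$, are nonzero.

Let $\cA := \cH^{-1}P$. By Lemma~\ref{LEMTHIN} we may shrink $W$ so that $\cH^0P$ and $\cH^{-2}(P \otimes P)$ have no nonzero sections with compact support. Then $H(U) = H^1_c(U,\cA)$ for all $U$. For $n=1$ this group is zero, a contradiction.

Let $n=2$. The sheaf $\cA \otimes \cA$ is a summand of $\cH^{-2}(P \otimes P)$, so
\begin{equation}\label{eqnosections} H^0_c(W,\cA \otimes \cA) = 0. \end{equation}
Considering $s \otimes s$, we also get $H^0_c(W,\cA)=0$. We will construct a section contradicting (\ref{eqnosections}).

\medskip
STEP 1: {\em Movable classes.} For open sets $N' \subset N$, call $a \in H(N)$ {\em movable in $N'$} if it lifts to $H(V)$ for every open $V \subset N'$. Every open $M$ contains an open $M'$ for which $H(M') \to H(M)$ has minimal rank. This rank is finite by Lemma~\ref{LEMRANK}, so all elements of the image are movable in $M'$. This has two consequences. First, there is a nonzero $u \in H(W)$ which is movable in some $W'$. Second, if $a$ is movable in $N'$ and $M \subset N'$, then $a$ has a lift to $H(M)$ which is itself movable in some $M' \subset M$.

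\medskip
STEP 2: {\em Connecting sections.} Let $V_+,V_- \subset W$ be disjoint open sets, and let $v_\pm \in H(V_\pm)$ be lifts of $u$. The sequence
\[ 0 \to H^0_c(W \setminus (V_+ \cup V_-),\cA) \to H(V_+) \oplus H(V_-) \to H(W) \]
is exact. So there is a unique section $s(v)$ with image $(v_+,-v_-)$, and $s(v) \neq 0$. Its support is compact, and it is nowhere dense in $W$ because $\cA$ is thin. If $V_\pm$ lie in disjoint open sets $B_\pm$ and $b_\pm \in H(B_\pm)$ are the images of $v_\pm$, then $s(v)$ restricts to $s(b)$, by naturality.

\medskip
STEP 3: {\em Four discs.} Make the following choices, in this order.
\begin{enumerate}
\item Disjoint open sets $B_\pm \subset W'$, and lifts $b_\pm \in H(B_\pm)$ of $u$ which are movable in open sets $B'_\pm \subset B_\pm$.
\item Disjoint open sets $N_\pm, M_\pm \subset B'_\pm$, and lifts $a_\pm \in H(N_\pm)$ of $b_\pm$ which are movable in open sets $N'_\pm \subset N_\pm$.
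\item Discs $V_\pm$ with closures in $M_\pm \setminus \supp s(a)$, and lifts $v_\pm \in H(V_\pm)$ of $b_\pm$.
\item Discs $U_\pm$ with closures in $N'_\pm \setminus \supp s(v)$, and lifts $w_\pm \in H(U_\pm)$ of $a_\pm$.
\end{enumerate}
The section $s(w)$ agrees with $s(a)$ outside $N_+ \cup N_-$, so its support misses the closures of $V_\pm$. The support of $s(v)$ misses the closures of $U_\pm$. Hence $s(v) \otimes s(w)$, which is defined on the complement of the four discs, has compact support disjoint from all four closures. It extends by zero to an element of $H^0_c(W,\cA \otimes \cA)$. Outside $B_+ \cup B_-$ it equals $s(b) \otimes s(b) \neq 0$. This contradicts (\ref{eqnosections}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROPPLANE}]
On an open set where $\DD F$ is locally constant, the map $F \to \DD\DD F$ becomes invertible after applying $\DD$. It is therefore invertible, and $F$ is locally constant there. So it suffices to show that every open $W_0$ contains an open set on which $G := \DD F$ is locally constant.

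Let $x \in W_0$. As $G_x$ is finite, Lemma~\ref{LEMRANK} (applied to $F$ and dualized) gives rational balls $x \in U' \subset U \subset W_0$ and a finite set $J \subset \Z$ with the following property: the image $V$ of $\bigoplus_{i \in J}H^i(U,G)$ in $H^*(U',G)$ is finite-dimensional and surjects onto $H^*(G_x)$. There are only countably many triples $(U',U,J)$. By Baire's theorem, one of them serves for a set of points $x$ which is dense in some open $W \subset U'$.

Choose $x_0 \in W$ at which the kernel of $V \to H^*(G_x)$ has maximal dimension. This kernel is contained in the kernels at all nearby points, hence equal to them. Shrink $W$, and replace $V$ by a graded complement of the kernel. A basis of $V$ now defines a map from a constant finite complex to $G|_W$ which is an isomorphism on a dense set of stalks. Its cone is a thin object of $\cT(W)$. By Lemma~\ref{LEMDISCS} the cone vanishes on an open subset, and $G$ is constant there.
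\end{proof}

\end{document}
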